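\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\begin{center}
{\LARGE\bf On the persistence of tokamak equilibria under}\\[6pt]
{\LARGE\bf three-dimensional deformations of the wall}\\[6pt]
{\LARGE\bf in ideal MHD}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{7mm}
\centerline{\bf\large Abstract}
\noindent We study static equilibria of ideal magnetohydrodynamics (MHD) in a prescribed toroidal vessel without symmetry. The basic state is any nondegenerate axisymmetric equilibrium with nested flux surfaces. Its pressure need not be small, and no arithmetic condition is imposed on its rotational transform. We prove that it persists under every sufficiently small three-dimensional deformation of the wall: the deformed vessel contains an exact piecewise smooth equilibrium, with finitely many nested current sheets, which is uniformly close to the basic state. If the linearized Grad--Shafranov operator is positive and the toroidal field is strong enough, these equilibria also satisfy the energy principle. We use no KAM theory. Instead, we arrange the magnetic fields on the two sides of each sheet to be non-parallel, which makes the equation for the sheets elliptic.

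\section{Introduction}

A plasma at rest in a vessel $\Omega\subset\mathbb{R}^3$ with a perfectly conducting wall is described by the system
\begin{equation}
\curl B\times B=\nabla p,\quad \dv B=0\quad\mbox{in }\Omega,\qquad B\cdot n=0\quad\mbox{on }\partial\Omega,
\label{mhs}
\end{equation}
where $B$ is the magnetic field, $p$ the pressure, and $n$ the outward unit normal. In terms of the total pressure $q=p+\frac12|B|^2$, the first equation is the conservation law
\begin{equation}
\dv(B\otimes B)=\nabla q,
\label{cons}
\end{equation}
which also makes sense for discontinuous fields.

Let $(R,\phi,Z)$ be cylindrical coordinates, and let $\Omega$ be obtained by rotating a plane domain $D$ about the $Z$-axis. Then \eqref{mhs} has the axisymmetric (``tokamak'') solutions
\begin{equation}
B=\nabla\psi\times\nabla\phi+F(\psi)\nabla\phi,\qquad p=p(\psi),
\label{axi}
\end{equation}
where $\psi(R,Z)$ solves the Grad--Shafranov equation
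\begin{equation}
-\dv\frac{\nabla\psi}{R}=R\,p'(\psi)+\frac{G'(\psi)}{R}\quad\mbox{in }D,\qquad \psi|_{\partial D}=0,\qquad G=\frac{F^2}{2}.
\label{GS}
\end{equation}
In equations posed in $D$ the divergence is the two-dimensional one.

No real vessel is exactly axisymmetric, and one would like to know whether \eqref{axi} survives a small deformation of the wall. Grad \cite{Grad} argued that in the class of smooth solutions it generally does not. The equation for the current has solvability conditions on every flux surface with rational rotational transform, and such surfaces are dense when the transform has shear. Smooth equilibria without continuous symmetry do exist, see Lortz \cite{Lortz} and the recent paper \cite{EPP} with its references. But these constructions need a mirror symmetry or select the domain themselves. The persistence theorems of Constantin, Drivas and Ginsberg concern symmetric deformations \cite{CDG1} or require a small external force \cite{CDG2}.

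The usual way around Grad's objection is to allow current sheets. In a \emph{stepped} equilibrium the vessel is divided by nested tori into regions with constant pressure and force-free fields, and $q$ is continuous across the tori. Bruno and Laurence \cite{BL} constructed stepped equilibria in tori close to axisymmetric ones. Enciso, Luque and Peralta-Salas \cite{ELP} constructed them in classes of tori far from symmetry. These two papers are the closest to ours. Both perturb a force-free field and solve the pressure balance on an interface by KAM methods, so that they work with Diophantine rotation numbers and small pressure jumps. They do not give solutions near a prescribed equilibrium \eqref{axi} with a pressure gradient of order one.

In computations, on the other hand, stepped equilibria are used for just this purpose \cite{SPEC}. The passage to infinitely many interfaces was studied formally and numerically in \cite{DHDH}. Loizu et al.\ \cite{Loizu} gave evidence, for a perturbed screw pinch, that jumps of the rotational transform remove the resonances. To our knowledge, the underlying existence question has remained open:
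\begin{quote}
Given a tokamak equilibrium, does every slightly deformed vessel contain an exact stepped equilibrium close to it?
\end{quote}
We answer it affirmatively for nondegenerate equilibria with nested flux surfaces. We also obtain non-symmetric equilibria with nonconstant pressure that satisfy the energy principle of Bernstein et al.\ \cite{BFKK}.

The main idea comes from the non-stationary theory. Trakhinin \cite{Tr} observed for the plasma-vacuum problem that if the magnetic fields $B^\pm$ on the two sides of the interface satisfy
\begin{equation}
B^+\times B^-\ne0,
\label{nc}
\end{equation}
then the derivatives of the front along $B^+$ and $B^-$ control its whole gradient, i.e., the symbol of the interface is elliptic. By means of a scalar potential he also converted the boundary term of the vacuum field into its energy. This led to the nonlinear well-posedness theorem of \cite{ST}. We apply both devices to the static problem, where \eqref{nc} removes the small divisors.

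Two difficulties remain. First, if we simply collect the current of \eqref{axi} into sheets, then \eqref{nc} can fail where the parallel current changes sign. We therefore add to $G$ a small zigzag which dominates the steps of the pressure. Second, an elliptic operator can have a kernel. We use the classical invariance of \eqref{GS} under $F^2\mapsto F^2+\lambda$. For large $\lambda$ there is no kernel, by a version of the Kruskal--Shafranov mechanism, and analyticity carries this information back to $\lambda$ near zero.

Section 2 contains the assumptions and the main results. In Section 3 we linearize the interface problem and prove its ellipticity. Section 4 treats the ``axisymmetric'' case, that is, the approximation of \eqref{axi} by stepped equilibria in the undeformed vessel. Section 5 treats the ``strong field'' case and completes the proofs. Open problems are collected in Section 6.

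\section{Stepped equilibria and main results}

\subsection{Basic state}

Let $D$ be a smooth, bounded, simply connected domain with $\overline D\subset\{R>0\}$. Let $\psi\in C^\infty(\overline D)$ solve \eqref{GS} with smooth profiles $p$ and $F$. We make three assumptions.
\begin{enumerate}
\item[(H1)] The function $\psi$ has exactly one critical point $(R_0,Z_0)$ in $\overline D$. It is a nondegenerate maximum, with value $M$.
\item[(H2)] $F>0$ on $[0,M]$.
\item[(H3)] The linearized operator $\mathcal L:H^1_0(D)\to H^{-1}(D)$,
\[
\mathcal Lv=-\dv\frac{\nabla v}{R}-\Bigl(R\,p''(\psi)+\frac{G''(\psi)}{R}\Bigr)v,
\]
is invertible.
\end{enumerate}
The case $F<0$ reduces to (H2) by a reflection. Assumption (H3) concerns axisymmetric perturbations only.

For example, (H1)--(H3) hold, with $\mathcal L$ positive, for the Solov'ev equilibrium
\[
\psi=a^2-R^2Z^2-\tfrac14(R^2-1)^2,\qquad p=4\psi,\qquad 0<a<\tfrac12,
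\]
with any constant $F>0$.

For $\lambda\ge0$ we denote by $B^\lambda$ the field \eqref{axi} with $F$ replaced by $\sqrt{F^2+\lambda}$. The pair $(B^\lambda,p)$ is again an equilibrium, with the same $\psi$ and $\mathcal L$. We extend $B^\lambda$ and $p$ continuously to a neighborhood of $\overline\Omega$.

Fix $\alpha\in(0,1)$. For small $\rho\in C^{2,\alpha}(\partial\Omega)$, let $\Omega^\rho$ be the solid torus bounded by $\{x+\rho(x)n(x):x\in\partial\Omega\}$.

\subsection{Class of solutions}

Let $\Sigma_1,\dots,\Sigma_N$ be nested $C^{2,\alpha}$ tori in the vessel, numbered from the inside, and let $\Sigma_{N+1}$ be the wall. They bound a solid torus $\Omega_0$ (the core) and toroidal shells $\Omega_j$ between $\Sigma_j$ and $\Sigma_{j+1}$. On $\Sigma_j$ the normal $n$ points outwards. The superscripts $+$ and $-$ mark the inner and outer sides, and $[f]=f^+-f^-$.

A \emph{stepped equilibrium} consists of constants $p_j,\mu_j$ and fields $B_j\in C^{1,\alpha}(\overline{\Omega_j})$, $j=0,\dots,N$, such that
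\begin{gather}
\curl B_j=\mu_jB_j,\quad\dv B_j=0\quad\mbox{in }\Omega_j,\qquad B_j\cdot n=0\quad\mbox{on }\partial\Omega_j,\label{belt}\\
[q]=0\quad\mbox{on }\Sigma_1,\dots,\Sigma_N.\label{jump}
\end{gather}
The piecewise defined pair $(B,p)$ then satisfies \eqref{cons} and $\dv B=0$ in the sense of distributions.

We call a pair $(A,\xi)$ \emph{admissible} if $A\in H^1(\Omega_j)$ for all $j$, $\xi=(\xi_1,\dots,\xi_N)$ with $\xi_j\in H^{1/2}(\Sigma_j)$, and
\[
n\times A^\pm=-\xi_jB^\pm\quad\mbox{on }\Sigma_j,\qquad n\times A=0\quad\mbox{on the wall}.
\]
For such pairs we set
\begin{equation}
W(A,\xi)=\sum_{j=0}^N\int_{\Omega_j}\bigl(|\curl A|^2-\mu_jA\cdot\curl A\bigr)-\sum_{j=1}^N\int_{\Sigma_j}[\partial_nq]\,\xi_j^2 .
\label{W}
\end{equation}
A plasma displacement $\zeta$ gives the admissible pair $A=\zeta\times B$, $\xi=\zeta\cdot n$. Twice its potential energy \cite{BFKK} is $W$ plus a compression term, which is nonnegative for $p\ge0$. We say that the equilibrium \emph{satisfies the energy principle} if $W\ge0$ on all admissible pairs.

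\subsection{Main results}

\begin{theorem}
Let the basic state satisfy {\rm(H1)--(H3)}. For every $\delta>0$ there is $\varepsilon>0$ such that, whenever $\|\rho\|_{C^{2,\alpha}}<\varepsilon$, the vessel $\Omega^\rho$ contains a stepped equilibrium $(B_\rho,p_\rho)$ with
\begin{equation}
\|B_\rho-B\|_{L^\infty(\Omega^\rho)}+\|p_\rho-p\|_{L^\infty(\Omega^\rho)}\le\delta .
\label{close}
\end{equation}
Condition \eqref{nc} holds everywhere on its interfaces. The number $N$ and the constants $p_j,\mu_j$ do not depend on $\rho$, and the interfaces depend on $\rho$ real analytically. Moreover, $\mu_j=0$ for $j\ge1$ and $p_N=p(0)$. If the profile $p$ is nondecreasing, then $p_0\ge p_1\ge\dots\ge p_N$.
\label{t1}
\end{theorem}

Thus, for any sequence of walls converging to $\partial\Omega$ in $C^{2,\alpha}$, there are exact equilibria converging uniformly to the basic state. If $p(0)=0$, their outermost shell is a vacuum region.

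\begin{theorem}
Suppose in addition that $\mathcal L$ is positive. For every $\delta>0$ there is $\lambda_0$ such that, for each $\lambda\ge\lambda_0$, Theorem \ref{t1} holds for the basic state $(B^\lambda,p)$ with equilibria that satisfy the energy principle.
\label{t2}
\end{theorem}

\section{Linearized problem}

In this section we fix an axisymmetric stepped equilibrium in $\Omega$ with $C^\infty$ interfaces, of the special form
\begin{equation}
\begin{array}{l}
B_0=\nabla\Psi\times\nabla\phi+\bigl(F_0+\mu(\Psi-s_1)\bigr)\nabla\phi,\\[3pt]
B_j=\nabla\Psi\times\nabla\phi+F_j\nabla\phi,\qquad j=1,\dots,N.
\end{array}
\label{form}
\end{equation}
Here $F_j$ and $s_1>\dots>s_{N+1}=0$ are constants, and the continuous function $\Psi(R,Z)$ satisfies
\begin{equation}
-R\dv\frac{\nabla\Psi}{R}=
\begin{cases}\mu F_0+\mu^2(\Psi-s_1)&\mbox{in the core},\\ 0&\mbox{in the shells},\end{cases}
\qquad \Psi|_{\Sigma_j}=s_j .
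\label{Psi}
\end{equation}
So $\mu_0=\mu$, and $\mu_j=0$ for $j\ge1$. We assume that
\begin{equation}
0<\mu\,|\Omega_0|^{1/3}<1 .
\label{small}
\end{equation}

\subsection{Reduction to a fixed domain}

We move $\Sigma_j$ by $\xi_jn$ and the wall by $\rho n$. In the displaced regions we solve \eqref{belt} with the following data. The circulation of $B_j$ along a toroidal loop on $\partial\Omega_j$ is $2\pi F_j$. For $j\ge1$, the poloidal flux of $B_j$, i.e., its flux through a ribbon joining toroidal loops on $\Sigma_j$ and $\Sigma_{j+1}$, is the same as for \eqref{form}. Let $\mathbb B(\xi,\rho)$ be the collection of the jumps $[q]$, pulled back to the original interfaces. The zeros of $\mathbb B$ are stepped equilibria.

\begin{proposition}
For small $(\xi,\rho)\in C^{2,\alpha}$ these fields exist and are unique. The map $\mathbb B$, with values in $C^{1,\alpha}$, is real analytic in $(\xi,\rho)$ and in the parameters $\mu,F_0,\dots,F_N$.
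\label{p31}
\end{proposition}

\begin{proof}
Choose a diffeomorphism $\Theta\in C^{2,\alpha}(\overline\Omega)$ that realizes the displacements, with $\Theta-{\rm id}$ depending linearly and boundedly on $(\xi,\rho)$. Put
\[
H=\det(\nabla\Theta)\,(\nabla\Theta)^{-1}B\circ\Theta,\qquad
\mathcal M=\frac{(\nabla\Theta)^{\sf T}\nabla\Theta}{\det\nabla\Theta}.
\]
Let $\mathcal V_j$ be the space of divergence-free $C^{1,\alpha}$ fields in the fixed region $\Omega_j$ that are tangent to its boundary. Then \eqref{belt} becomes
\[
H\in\mathcal V_j,\qquad\curl(\mathcal MH)=\mu_jH .
\]
The circulations of $B$ are those of $\mathcal MH$, and the fluxes of $B$ are those of $H$. Let $\Pi$ be the Leray projector onto $\mathcal V_j$, which is bounded in $C^{1,\alpha}$.

In a shell, the curl-free elements of $\mathcal V_j$ are spanned by $\nabla\phi$ and $Y=\nabla\Psi\times\nabla\phi$. Our problem reads $\Pi(\mathcal MH)=F_j\nabla\phi+cY$, with an unknown constant $c$ and a prescribed poloidal flux of $H$. For $\mathcal M=I$ this linear problem is invertible, because $Y$ has nonzero poloidal flux.

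In the core, let $K$ be the Biot--Savart operator, so that $\curl KH=H$ for $H\in\mathcal V_0$. The innermost horizontal circle on $\Sigma_1$ bounds a disc outside the core, so $KH$ has zero circulation along it. Our problem therefore reads
\[
\Pi(\mathcal MH-\mu KH)=F_0\nabla\phi .
\]
The operator $\Pi K$ is compact on $\mathcal V_0$. By Schur's test its $L^2$ norm is at most
\[
\sup_x\int_{\Omega_0}\frac{dy}{4\pi|x-y|^2}\le|\Omega_0|^{1/3}.
\]
In view of \eqref{small}, the problem is invertible for $\mathcal M=I$.

In both cases we invert an operator depending analytically on $\Theta$ and $\mu$. Finally, $|B|^2\circ\Theta=(\mathcal MH\cdot H)/\det\nabla\Theta$.
\end{proof}

By uniqueness, for axisymmetric $\xi$ and $\rho=0$ the fields again have the form \eqref{form}, \eqref{Psi}, with the same constants.

\subsection{Ellipticity of the interface symbol}

Let $\mathbb B'=D_\xi\mathbb B(0,0)$, and let $Q_j$ be the variation of $B_j$ at a fixed point of space. Differentiating \eqref{belt} and $[q]$, we get
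\begin{gather}
\curl Q_j=\mu_jQ_j,\qquad\dv Q_j=0\qquad\mbox{in }\Omega_j,\nonumber\\
Q^\pm\cdot n=g_j^\pm:=\dv_{\Sigma_j}(\xi_jB^\pm)\quad\mbox{on }\Sigma_j,\qquad Q\cdot n=0\quad\mbox{on the wall},\label{g}\\
(\mathbb B'\xi)_j=[B\cdot Q]+[\partial_nq]\,\xi_j .\label{lin}
\end{gather}
The maps $\xi\mapsto Q$ and $\mathbb B'$ commute with rotations about the $Z$-axis. Since $g_j^\pm$ has zero integral, we can introduce scalar potentials:
\begin{equation}
Q_j=\nabla f_j+Q_j',\qquad\Delta f_j=0,\qquad\partial_nf_j=Q_j\cdot n\quad\mbox{on }\partial\Omega_j .
\label{pot}
\end{equation}
The field $Q_j'$ is divergence-free and tangent to the boundary, and $\curl Q_j'=\mu_jQ_j$.

\begin{proposition}
If \eqref{nc} holds on all interfaces, then $\mathbb B':C^{2,\alpha}\to C^{1,\alpha}$ is a Fredholm operator of index zero. The same is true of its restriction to axisymmetric functions.
\label{p32}
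\end{proposition}

\begin{proof}
Proposition \ref{p31} gives $\|Q_j\|_{C^{1,\alpha}}\le C\|\xi\|_{C^{2,\alpha}}$. The Schauder estimate for the div-curl system then gives $\|Q_j'\|_{C^{2,\alpha}}\le C\|\xi\|_{C^{2,\alpha}}$. Hence $[B\cdot Q']$ and $[\partial_nq]\xi$ define compact operators.

The Neumann-to-Dirichlet map of a smooth domain is a pseudodifferential operator with principal symbol $|k|^{-1}$, and its blocks between different boundary components are smoothing \cite[Ch.~7]{Taylor}. Therefore $\xi\mapsto[B\cdot\nabla f]$ is a first-order pseudodifferential operator with diagonal principal symbol
\begin{equation}
-\frac{(B^+\cdot k)^2+(B^-\cdot k)^2}{|k|},\qquad k\in T^*\Sigma_j\setminus0 .
\label{symb}
\end{equation}
By \eqref{nc} this symbol is strictly negative. Elliptic operators are Fredholm in H\"older spaces \cite[Ch.~13]{Taylor}. The segment joining our operator to the invertible operator $-(1-\Delta_\Sigma)^{1/2}$ consists of elliptic operators commuting with rotations. This proves both assertions.
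\end{proof}

\section{``Axisymmetric'' case}

By (H1) and \eqref{GS},
\[
J:=R_0^2\,p'(M)+G'(M)>0 .
\]
Put $\mu_*=J/F(M)$. To $\mu\in(0,\mu_*]$ we associate
\begin{equation}
\nu=\mu^2,\qquad\lambda=\frac{J^2}{\mu^2}-F(M)^2\ge0 .
\label{lam}
\end{equation}
For an equilibrium \eqref{form} we write $\sigma_j\subset D$ for the cross-section of $\Sigma_j$. On $\Sigma_j$ we set
\begin{equation}
b^\pm=\frac{|\nabla\Psi^\pm|}{R},\qquad F^+=F_{j-1},\quad F^-=F_j,\qquad h=R\Bigl(b^+-\frac{F^+}{F^-}\,b^-\Bigr).
\label{h}
\end{equation}
In our construction $\partial_n\Psi^\pm<0$, so that \eqref{nc} is equivalent to $h\ne0$.

\begin{proposition}
For every $\delta>0$ there are $N$, levels $s_j$, pressures $p_j$, and a family of smooth axisymmetric stepped equilibria \eqref{form}--\eqref{small}, parametrized by $\mu\in(0,\mu_*]$, with the following properties.
\begin{enumerate}
\item[\rm(a)] The equilibrium with parameter $\mu$ is within $\delta$ of $(B^\lambda,p)$ in $L^\infty(\Omega)$. The $p_j$ have the properties stated in Theorem \ref{t1}.
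\item[\rm(b)] The curves $\sigma_j$ depend continuously, in $C^3$, on $\nu\in[0,\mu_*^2]$. The constants $F_j>0$ are analytic in $\mu$, $F_0=J/\mu$, and $F_j^2-F_0^2$ is bounded.
\item[\rm(c)] $|h|\ge c>0$, with $c$ independent of $\mu$.
\item[\rm(d)] The kernel of $\mathbb B'$ contains no nonzero axisymmetric element.
\item[\rm(e)] If $\mathcal L$ is positive, then for each $\mu$ there is $c>0$ such that all axisymmetric admissible pairs satisfy
\begin{equation}
W(A,\xi)\ge c\Bigl(\sum_j\|\curl A\|^2_{L^2(\Omega_j)}+\|\xi\|^2_{H^{1/2}}\Bigr).
\label{coer}
\end{equation}
\end{enumerate}
\label{p41}
\end{proposition}

We first choose a small parameter $\eta$, which fixes the size of the core, and then a large $N$. All estimates in Sections 4.1 and 4.2 are uniform in $\nu\in[0,\mu_*^2]$.

\subsection{Modification near the magnetic axis}

Extend $p$ and $G$ smoothly to $\mathbb R$. Let $\omega(t)\in[0,1]$ be smooth, with $\omega=0$ for $t\le M-2\eta$, $\omega=1$ for $t\ge M-\eta$, and $|\omega'|\le2/\eta$. Put $s_1=M-\eta/2$ and define new profiles by
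\begin{equation}
\tilde p'=(1-\omega)p',\qquad\tilde G'=(1-\omega)G'+\omega\bigl(J+\nu(t-s_1)\bigr),
\label{mod}
\end{equation}
with $\tilde p(0)=p(0)$ and $\tilde G(0)=G(0)$. They differ from $p$ and $G$ by $O(\eta)$ on $[0,M+\eta]$.

\begin{lemma}
For small $\eta$, problem \eqref{GS} with the profiles \eqref{mod} has a smooth solution $u$, depending smoothly on $\nu$, such that
\[
\|u-\psi\|_{L^\infty}\le C\eta^{5/4},\qquad\|u-\psi\|_{C^2}\le C\eta^{1/4}.
\]
The operator $\mathcal L_\nu$ obtained by linearizing at $u$ is invertible. It is positive if $\mathcal L$ is.
\label{l41}
\end{lemma}

\begin{proof}
The right-hand side of \eqref{GS} changes by
\[
e(x,t)=\omega(t)\Bigl(\frac{J+\nu(t-s_1)-G'(t)}{R}-R\,p'(t)\Bigr).
\]
Let $\|v\|_{L^\infty}\le\eta$. By (H1), the function $e(x,\psi+v)$ is supported in a disc of radius $C\eta^{1/2}$ about $(R_0,Z_0)$. By the definition of $J$, at $t=\psi+v$ we have
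\[
|e|\le C\eta^{1/2},\qquad|\partial_te|\le C\eta^{-1/2},\qquad|\nabla_xe|\le C .
\]
So $e$ and $\partial_te$ have $L^{4/3}$ norms $O(\eta^{5/4})$ and $O(\eta^{1/4})$.

The equation for $v=u-\psi$ is $\mathcal Lv=e(x,\psi+v)+r(x,v)$, where $r$ is smooth and vanishes to second order at $v=0$. Since $\mathcal L^{-1}$ maps $L^{4/3}$ to $W^{2,4/3}\subset L^\infty$, the contraction principle gives a solution with $\|v\|_{L^\infty}\le C\eta^{5/4}$.

The right-hand side is $O(\eta^{1/2})$ in $L^\infty$, hence $|\nabla v|\le C\eta^{1/2}$. Then $|\nabla u|\le C\eta^{1/2}$ on the above disc, and $e(x,u(x))$ has a bounded Lipschitz constant. Its $C^{1/2}$ norm is therefore $O(\eta^{1/4})$, and the Schauder estimate gives the $C^2$ bound.

Finally, $\mathcal L_\nu-\mathcal L$ is a potential of size $O(\eta^{1/4})$ in $L^{4/3}$. As $H^1_0(D)\subset L^8$, it is small as an operator from $H^1_0$ to $H^{-1}$. Smoothness in $x$ and $\nu$ follows from elliptic regularity and the implicit function theorem.
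\end{proof}

For small $\eta$ the function $u$ satisfies (H1), and $\max u>M-\eta/8$. The disc $D_0=\{u>s_1\}$ has area $O(\eta)$. We fix $\eta$ so small that the errors in Lemma \ref{l41} and in the profiles are much smaller than $\delta$, and that \eqref{small} holds with a margin for the solid torus generated by $D_0$ and for $\mu=\mu_*$. From now on the constants may depend on $\eta$.

\subsection{Step profiles}

Put
\[
\kappa=N^{-1/2},\qquad s_j=s_1\Bigl(1-\frac{j-1}{N}\Bigr),\quad j=1,\dots,N+1 .
\]
Define profiles $P$ and $\Gamma$ by $P=\tilde p$, $\Gamma=\tilde G$ for $t>s_1$, and by
\begin{equation}
P=p_j:=\tilde p(s_{j+1}),\qquad\Gamma=\Gamma_j:=\tilde G(s_{j+1})+(-1)^j\kappa\qquad\mbox{for }s_{j+1}<t<s_j .
\label{steps}
\end{equation}
The term $(-1)^j\kappa$ is the zigzag mentioned in Section 1. We look for a critical point of
\begin{equation}
\int_D\Bigl(\frac{|\nabla\Psi|^2}{2R}-R\,P(\Psi)-\frac{\Gamma(\Psi)}{R}\Bigr)\,dR\,dZ .
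\label{action}
\end{equation}
The profiles are discontinuous, so we take the positions of the level curves as the unknown. This is in the spirit of the many-layer approximation of stratified water waves in \cite{CW}.

Let $\chi$ be a smooth function of $u$, with $\chi=0$ for $u\le M-\eta/3$ and $\chi=1$ for $u\ge M-\eta/4$. For a function $v$ that vanishes on $\partial D$ and is small in $W^{1,\infty}$, put
\begin{equation}
E=-(1-\chi)\frac{\nabla u}{|\nabla u|^2},\qquad\Phi_v={\rm id}+vE,\qquad\Psi_v=(u+\chi v)\circ\Phi_v^{-1}.
\label{hodo}
\end{equation}
The map $\Phi_v$ is a bi-Lipschitz homeomorphism of $\overline D$. Let $S(v)$ be the value of \eqref{action} at $\Psi_v$. Changing variables by $\Phi_v$, we obtain
\[
S(v)=\int_D\bigl(\ell_0+a_1\ell_1+a_2\ell_2\bigr)(x,v,\nabla v)\,dx,
\]
where $a_1=(P-\tilde p)(u)$ and $a_2=(\Gamma-\tilde G)(u)$. The $\ell_i$ are smooth functions independent of $N$, and $\ell_0$ is the density for the profiles \eqref{mod}. The coefficients $a_i$ do not involve $v$, because $P-\tilde p$ and $\Gamma-\tilde G$ vanish for $t>s_1$, while $\chi=0$ near $\{u\le s_1\}$. They satisfy $|a_i|\le C\kappa$.

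For smooth $v$ we have $\Psi_{\tau v}=u+\tau v+O(\tau^2)$. Hence $\int\ell_0$ has a critical point at $v=0$, with second variation $\mathcal L_\nu$. The coefficients of $S''(v)$ differ from those of this second variation by $O(\|v\|_{W^{1,\infty}}+\kappa)$ in $L^\infty$. Consequently, for large $N$ and for $v_1,v_2$ in a fixed small ball of $W^{1,\infty}$,
\begin{equation}
\|v_1-v_2\|_{H^1}\le C\|S'(v_1)-S'(v_2)\|_{H^{-1}} .
\label{stab}
\end{equation}
If $\mathcal L$ is positive, then in the same ball
\begin{equation}
S''(v)(w,w)\ge c\|w\|^2_{H^1},\qquad w\in H^1_0(D).
\label{pos}
\end{equation}

On the annulus $D_1=\{u<s_1\}$ we use coordinates $(t,\theta)$, where $t=u$ and $\theta$ is a smooth angle. Introduce the spaces
\begin{gather*}
\mathcal Y=\bigl\{f:\ f|_{D_0}\in H^4,\ \ f|_{D_1}\in L^\infty\cap L^2_tH^4_\theta\bigr\},\\
\mathcal X=\bigl\{v\in H^1_0(D):\ v,\nabla v\in\mathcal Y\bigr\}.
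\end{gather*}
By Moser's inequalities, applied in $D_0$ and on each circle $t={\rm const}$, $\mathcal Y$ is a Banach algebra on which composition with a smooth function is a smooth map. Since $a_i$ does not depend on $\theta$, we have $\|a_i\|_{\mathcal Y}\le C\kappa$. The next lemma is a regularity statement for laminates, cf.\ \cite{CKV}.

\begin{lemma}
If $v\in H^1_0(D)$ and $\mathcal L_\nu v=\dv{\bf f}+f_0$, then
\[
\|v\|_{\mathcal X}\le C\bigl(\|{\bf f}\|_{\mathcal Y}+\|f_0\|_{\mathcal Y}\bigr).
\]
\label{l42}
\end{lemma}

\begin{proof}
Invertibility of $\mathcal L_\nu$ bounds $v$ in $H^1$. The smooth vector field $T=\nabla^\perp u\cdot\nabla$ is tangent to all level curves of $u$, including $\partial D$. On $D_1$ it is a nonvanishing multiple of $\partial_\theta$. Difference quotients along its flow bound $T^iv$ in $H^1(D)$ for $i\le4$.

In particular, the trace of $v$ on $\partial D_0$ is bounded in $H^{9/2}$. The elliptic estimate for the Dirichlet problem in $D_0$ then bounds $v$ in $H^5(D_0)$.

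In $D_1$ we already control $\nabla v$ in $L^2_tH^4_\theta$. So $v$ and $\partial_\theta v$ are bounded in $H^1_tH^1_\theta\subset L^\infty$. In the coordinates $(t,\theta)$ the equation has the form $\partial_tz_1+\partial_\theta z_2=z_0$, where all $z_i$ are bounded in $L^2_tH^4_\theta$ and
\[
z_1=\gamma_1\partial_tv+\gamma_2\partial_\theta v+\boldsymbol\gamma\cdot{\bf f}
\]
with smooth coefficients and $\gamma_1>0$. Hence $z_1$ is bounded in $H^1_tH^1_\theta\subset L^\infty$. This bounds $\partial_tv$ in $L^\infty$.
\end{proof}

By Lemma \ref{l42}, the map $v\mapsto v-\mathcal L_\nu^{-1}S'(v)$ is smooth on a ball of $\mathcal X$. Its value at zero is $O(\kappa)$, and its derivative is $O(\|v\|_{\mathcal X}+\kappa)$. For large $N$ it has a unique fixed point $v$ in a fixed small ball, and
\begin{equation}
S'(v)=0,\qquad\|v\|_{\mathcal X}\le C\kappa .
\label{v}
\end{equation}
The sets $D_0,D_1$ and the level curves of $u$ in $D_1$ can be identified for different $\nu$ by a smooth family of diffeomorphisms of $\overline D$. After this identification $v$ is continuous in $\nu$ with values in $\mathcal X$. The traces of $v$ on the curves $\{u=s_j\}$ are then continuous in $\nu$ with values in $H^4\subset C^3$.

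We claim that $v$ is smooth up to the boundary in $D_0$ and in each layer $\{s_{j+1}<u<s_j\}$. We use the parameter trick of Angenent \cite{Ang}. Let $\varphi_\tau$ be the flow of $T$. It preserves $u$, and therefore $a_1$ and $a_2$. So $v\circ\varphi_\tau$ is a critical point of a functional of the same form, with $\ell_i$ depending smoothly on $\tau$. For small $\tau$ it lies in the ball of uniqueness. The implicit function theorem shows that $\tau\mapsto v\circ\varphi_\tau$ is smooth with values in $\mathcal X$. Thus $T^iv\in\mathcal X$ for all $i$.

In a layer the coefficients $a_i$ are smooth, and the Euler--Lagrange equation expresses $\partial_t^2v$ through derivatives of lower order in $t$. By induction all derivatives of $v$ are bounded there. In $D_0$ we have a smooth elliptic equation with smooth Dirichlet data, and Schauder theory applies. This proves the claim.

\subsection{Proof of Proposition \ref{p41}}

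Let $\Psi=\Psi_v$ and $\sigma_j=\Phi_v(\{u=s_j\})$. These are smooth nested curves. Let $p_0=\tilde p(s_1)$, and define
\begin{equation}
F_0=\frac J\mu,\qquad\frac{F_j^2}{2}=\frac{F_0^2}{2}+\Gamma_j-\tilde G(s_1),\quad F_j>0 .
\label{Fj}
\end{equation}
With this choice, half the square of the coefficient of $\nabla\phi$ in \eqref{form} equals $\Gamma(\Psi)+F_0^2/2-\tilde G(s_1)$, both in the core and in the shells. By \eqref{lam}, this is $G(\psi)+\lambda/2$ up to an error $O(\eta)+C\kappa$. In particular, \eqref{Fj} makes sense by (H2).

We compute $S'$ at a piecewise $C^2$ function $v$. A variation $w$ of $v$ produces a variation $\dot\Psi$ of $\Psi_v$ and normal displacements $\xi_j$ of the curves, where
\begin{equation}
\dot\Psi\circ\Phi_v=mw,\qquad m=\chi-E\cdot(\nabla\Psi_v\circ\Phi_v),\qquad\xi_j\circ\Phi_v=w\,E\cdot(n\circ\Phi_v).
\label{var}
\end{equation}
The factor $m$ is close to $1$. On $\sigma_j$ we have $\dot\Psi^\pm=-\xi_j\partial_n\Psi^\pm$. Integration by parts in each region gives
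\begin{equation}
S'(v)w=\int_{D\setminus\cup\sigma_j}\mathcal R\,\dot\Psi-\sum_{j=1}^N\int_{\sigma_j}R\,[q]\,\xi_j .
\label{first}
\end{equation}
Here $R\,\mathcal R$ is the difference of the two sides of the differential equation in \eqref{Psi}, and $q$ is computed from \eqref{form}. Therefore \eqref{v} yields \eqref{Psi} and \eqref{jump}. We have obtained a stepped equilibrium, and \eqref{small} holds for large $N$ by the choice of $\eta$.

\medskip\noindent{\it Properties {\rm(a)} and {\rm(b)}.}
By \eqref{v}, $\|\Psi-u\|_{W^{1,\infty}}\le C\kappa$. In particular, $\partial_n\Psi^\pm<0$. Together with Lemma \ref{l41} and \eqref{mod}, \eqref{steps}, \eqref{Fj}, this gives (a) for large $N$. Property (b) follows from \eqref{Fj}, from the fact that $\tilde G$ is affine in $\nu$, and from the continuity of the traces of $v$.

\medskip\noindent{\it Property {\rm(c)}.}
By \eqref{steps}, on every interface $|[p]|\le C\kappa^2$, whereas the jump $[\Gamma]=[F^2]/2$ satisfies $|[\Gamma]|\ge\kappa/2$. Condition \eqref{jump} reads $[b^2]=-2[p]-2[\Gamma]/R^2$. Hence
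\[
(b^+)^2-\Bigl(\frac{F^+}{F^-}\Bigr)^2(b^-)^2=-2[p]-2[\Gamma]\Bigl(\frac1{R^2}+\frac{(b^-)^2}{(F^-)^2}\Bigr).
\]
For large $N$ the modulus of the right-hand side is at least $c\kappa$. Since $b^\pm$ and $F^+/F^-$ are bounded, (c) follows.

\medskip\noindent{\it Property {\rm(d)}.}
Let $\xi$ be axisymmetric and $\mathbb B'\xi=0$. Move the interfaces by $\tau\xi$, and let $\Psi^\tau$ solve \eqref{Psi} in the displaced regions. For small $\tau$ the function $\Psi^\tau$ is close to $u$ in $W^{1,\infty}$. So the equation
\[
\Psi^\tau\bigl(x+v^\tau E(x)\bigr)=u(x)+\chi(x)v^\tau
\]
defines a piecewise $C^2$ function $v^\tau$, small in $W^{1,\infty}$, with $\Psi_{v^\tau}=\Psi^\tau$. For this function $\mathcal R=0$, and $[q]=\mathbb B(\tau\xi,0)=O(\tau^2)$. By \eqref{first} and \eqref{stab},
\[
\|v^\tau-v\|_{H^1}=O(\tau^2).
\]
Taking traces on $\{u=s_j\}$, we see that the interfaces move only by $O(\tau^2)$ in $L^2$. Thus $\xi=0$.

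\medskip\noindent{\it Property {\rm(e)}.}
By density we may take the pair $(A,\xi)$ piecewise smooth. Write the toroidal part of $A$ as $\dot\Psi\nabla\phi$, so that $\curl A=\nabla\dot\Psi\times\nabla\phi+\dot F\nabla\phi$ for some function $\dot F$. Admissibility gives $\dot\Psi^\pm=-\xi_j\partial_n\Psi^\pm$ on $\Sigma_j$, and $\dot\Psi=0$ on the wall. Hence $\dot\Psi$ and $\xi$ come, by \eqref{var}, from a single function $w\in H^1_0(D)$.

We differentiate \eqref{first} at the critical point and integrate by parts. The boundary terms containing $\partial_n\dot\Psi$ cancel, and we get
\begin{multline*}
2\pi S''(v)(w,w)=\sum_{j=0}^N\int_{\Omega_j}\frac{|\nabla\dot\Psi|^2-\mu_j^2\dot\Psi^2}{R^2}\\
-\mu\int_{\Sigma_1}\frac{F_0\,\xi_1\dot\Psi^+}{R^2}-\sum_{j=1}^N\int_{\Sigma_j}[\partial_nq]\,\xi_j^2 .
\end{multline*}
On the other hand, the toroidal component of $n\times A^+$ on $\Sigma_1$ is $-\xi_1F_0\nabla\phi$. Therefore
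\[
\int_{\Omega_0}A\cdot\curl A=2\int_{\Omega_0}\frac{\dot\Psi\dot F}{R^2}+\int_{\Sigma_1}\frac{F_0\,\xi_1\dot\Psi^+}{R^2}.
\]
Substituting this in \eqref{W}, we obtain
\[
W(A,\xi)=2\pi S''(v)(w,w)+\sum_{j=0}^N\int_{\Omega_j}\frac{(\dot F-\mu_j\dot\Psi)^2}{R^2}.
\]
Now \eqref{coer} follows from \eqref{pos} and the trace theorem. Proposition \ref{p41} is proved.

\section{``Strong field'' case}

We fix the family of Proposition \ref{p41} and let $\mu\to0$. In Sections 5.1 and 5.2 the constants may depend on $\eta$ and $N$, but not on $\mu$. By (b), the regions form a compact family in $C^3$, and $\Psi$ is bounded in $C^{2,\alpha}$ in each of them. Moreover,
\begin{equation}
C^{-1}\le\mu F_j\le C,\qquad|B_j|\le C/\mu,\qquad|[\partial_nq]|\le C .
\label{bds}
\end{equation}
The last bound holds because the large constants $F_j^2$ enter $[\partial_nq]$ only through their differences, and $\mu F_0=J$.

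We write $\|\cdot\|_s$ for the $H^s$ norm on the interfaces. A function or a vector field is called \emph{mean-free} if its average over rotations about the $Z$-axis is zero.

\subsection{Estimate of the front}

\begin{lemma}
For small $\mu$ and mean-free $\xi$, the functions $g^\pm=\dv_\Sigma(\xi B^\pm)$ satisfy
\begin{equation}
\|\xi\|_{1/2}+\mu^{-1/2}\|\xi\|_0\le C\bigl(\|g^+\|_{-1/2}+\|g^-\|_{-1/2}\bigr).
\label{key}
\end{equation}
\label{l51}
\end{lemma}

\begin{proof}
Consider one interface, and let $l$ be the suitably oriented arc length on its cross-section. Then
\[
g^\pm=\frac1R\,\partial_l(R\,b^\pm\xi)+\frac{F^\pm}{R^2}\,\partial_\phi\xi .
\]
As in \cite{Tr}, we resolve these two relations for the gradient of the front. Put $\zeta=h\xi$, with $h$ from \eqref{h}. This function is mean-free, and
\[
\partial_l\zeta=R\Bigl(g^+-\frac{F^+}{F^-}\,g^-\Bigr),\qquad
F^-\partial_\phi\zeta=hR^2g^--hR\,\partial_l\Bigl(\frac{R\,b^-}{h}\,\zeta\Bigr).
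\]
By (b) and (c), the functions $b^-$, $h$, and $1/h$ are bounded in $C^1$. Hence
\[
\|\partial_l\zeta\|_{-1/2}+F^-\|\partial_\phi\zeta\|_{-1/2}\le C\bigl(\|g^+\|_{-1/2}+\|g^-\|_{-1/2}+\|\zeta\|_0\bigr).
\]
Expand $\zeta$ in a Fourier series with poloidal and toroidal wave numbers $k=(k_1,k_2)$. Only $|k_2|\ge1$ occurs. For $F^-\ge1$ we then have
\[
\frac{k_1^2+(F^-)^2k_2^2}{|k|}\ge c\,\bigl(|k|+F^-\bigr).
\]
Thus the left-hand side of the previous estimate controls $\|\zeta\|_{1/2}+(F^-)^{1/2}\|\zeta\|_0$. By \eqref{bds}, for small $\mu$ the term $C\|\zeta\|_0$ is absorbed, and \eqref{key} follows.
\end{proof}

\subsection{Invertibility of the linearized operator}

\begin{proposition}
There is $\mu^\circ>0$ such that $\mathbb B'$ is invertible for $0<\mu\le\mu^\circ$. The values $\mu\in(0,\mu_*)$ for which $\mathbb B'$ is not invertible have no accumulation point in this interval.
\label{p51}
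\end{proposition}

\begin{proof}
By (c) and Proposition \ref{p32}, invertibility is equivalent to injectivity. Let $\mathbb B'\xi=0$. The rotational average of $\xi$ is also in the kernel, so it vanishes by (d). Thus $\xi$ is mean-free, and so are the fields $Q_j$ and $Q_j'$ in \eqref{pot}.

The curl-free elements of $\mathcal V_j$ are axisymmetric, so $Q_j'$ is orthogonal to them. Hence $Q_j'=0$ in the shells. In the core,
\[
\|Q_0'\|_{H^1}\le C\|\curl Q_0'\|_{L^2}\le C\mu\bigl(\|\nabla f_0\|_{L^2}+\|Q_0'\|_{L^2}\bigr).
\]
For small $\mu$ this gives $\|Q_0'\|_{H^1}\le C\mu\|\nabla f_0\|_{L^2}$.

We multiply \eqref{lin} by $\xi_j$ and integrate. By \eqref{g} and \eqref{pot}, the potentials turn the main boundary term into the energy:
\[
\sum_{j=1}^N\int_{\Sigma_j}\xi_j\,[B\cdot\nabla f]=-\sum_{j=1}^N\int_{\Sigma_j}[f\,\partial_nf]=-\mathcal E^2,\qquad
\mathcal E^2:=\sum_{j=0}^N\int_{\Omega_j}|\nabla f_j|^2 .
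\]
Using \eqref{bds}, we obtain
\[
\mathcal E^2=\int_{\Sigma_1}\xi_1B_0\cdot Q_0'+\sum_{j=1}^N\int_{\Sigma_j}[\partial_nq]\,\xi_j^2\le C\|\xi\|_0\,\mathcal E+C\|\xi\|_0^2 .
\]
The normal trace theorem gives $\|g^\pm\|_{-1/2}\le C\mathcal E$. By \eqref{key}, $\|\xi\|_0\le C\mu^{1/2}\mathcal E$. For small $\mu$ it follows that $\mathcal E=0$ and $\xi=0$.

Now let $\mu'\in(0,\mu_*)$. We use the equilibrium with parameter $\mu'$ as the reference state of Section 3, and let $\mu$ and $F_j(\mu)$ vary in $\mathbb B$. By (d) and Proposition \ref{p32}, $\mathbb B'$ is invertible on axisymmetric functions. The analytic implicit function theorem and the continuity in (b) show that, for $\mu$ near $\mu'$, the interfaces of our family are normal graphs of functions $\xi(\mu)$ which are analytic in $\mu$.

So $D_\xi\mathbb B(\xi(\mu),0)$ is an analytic family of Fredholm operators of index zero. Since $[q]$ vanishes on the interfaces, tangential displacements do not contribute to this derivative. It therefore coincides with the operator $\mathbb B'$ of the equilibrium with parameter $\mu$, up to a change of variables and multiplication by a smooth nonvanishing function.

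By the Lyapunov--Schmidt reduction, the values of $\mu$ near $\mu'$ at which invertibility fails are the zeros of an analytic determinant. They either fill a neighborhood of $\mu'$ or do not accumulate at $\mu'$. The set of points $\mu'$ of the first kind is thus both open and closed in $(0,\mu_*)$. It contains no small $\mu'$, so it is empty.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Apply Proposition \ref{p41} with $\delta/3$ in place of $\delta$. By \eqref{lam}, $\lambda\to0$ as $\mu\to\mu_*$. By Proposition \ref{p51} we can choose $\mu<\mu_*$ such that $\mathbb B'$ is invertible and $\|B^\lambda-B\|_{L^\infty}\le\delta/3$.

Proposition \ref{p31} and the implicit function theorem now give an analytic map $\rho\mapsto\xi(\rho)$, defined for small $\|\rho\|_{C^{2,\alpha}}$, with $\xi(0)=0$ and $\mathbb B(\xi(\rho),\rho)=0$. This is a stepped equilibrium in $\Omega^\rho$ with the same constants $p_j,\mu_j$.

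As $\rho\to0$, we have $\Theta\to{\rm id}$ in $C^{2,\alpha}$, and $B_\rho\circ\Theta$ converges to the axisymmetric stepped field in $C^{1,\alpha}$ in each region. Hence \eqref{nc} persists. Since the extended basic state is continuous, \eqref{close} holds for small $\rho$. Theorem \ref{t1} is proved.

\subsection{Proof of Theorem \ref{t2}}

We use the same family. By \eqref{lam}, large $\lambda$ corresponds to small $\mu$. Then $\mathbb B'$ is invertible by Proposition \ref{p51}, and the preceding argument gives equilibria in $\Omega^\rho$ close to $(B^\lambda,p)$. It remains to study $W$.

First let $\rho=0$. We show that \eqref{coer} holds for all admissible pairs. The axisymmetric and mean-free parts of a pair are orthogonal with respect to $W$, and the first of them is covered by (e). So let $(A,\xi)$ be mean-free, and put $\mathcal E^2=\sum_j\|\curl A\|^2_{L^2(\Omega_j)}$. On the interfaces,
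\[
n\cdot\curl A^\pm=-\dv_\Sigma(n\times A^\pm)=g^\pm .
\]
Lemma \ref{l51} therefore gives
\begin{equation}
\|\xi\|_{1/2}+\mu^{-1/2}\|\xi\|_0\le C\mathcal E .
\label{xiE}
\end{equation}

Subtracting from $A$ the gradient of a function vanishing on $\Sigma_1$, we may assume that $\dv A=0$ in the core. This changes neither $W$ nor admissibility. Since $\Sigma_1$ is connected, $A=\curl U$ in $\Omega_0$ with $\|U\|_{H^1}\le C\|A\|_{L^2}$. Integrating $A\cdot\curl U$ by parts, we find
\begin{equation}
\|A\|_{L^2(\Omega_0)}\le C\bigl(\mathcal E+\|\xi_1B_0\|_0\bigr)\le C\bigl(\mathcal E+\mu^{-1}\|\xi\|_0\bigr).
\label{gauge}
\end{equation}
This bound holds for any admissible pair in this gauge. From \eqref{bds}, \eqref{xiE}, and \eqref{gauge} we get
\[
W\ge\mathcal E^2-C\bigl(\mu\mathcal E^2+\|\xi\|_0\,\mathcal E+\|\xi\|_0^2\bigr)\ge(1-C\mu^{1/2})\,\mathcal E^2 .
\]
Together with \eqref{xiE}, this proves \eqref{coer} for small $\mu$.

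Now fix such a $\mu$ and let $\rho\to0$. Given an admissible pair $(A,\xi)$ in $\Omega^\rho$, put $\hat A=(\nabla\Theta)^{\sf T}A\circ\Theta$. The integral of $A\cdot\curl A$ is invariant under this pull-back, and the integral of $|\curl A|^2$ becomes that of $\mathcal M\curl\hat A\cdot\curl\hat A$. The boundary conditions become
\[
n\times\hat A^\pm=-\hat\xi\,H^\pm ,
\]
where $H$ is the transformed equilibrium field from Section 3.1, and $\hat\xi$ equals $\xi\circ\Theta$ times a factor tending to $1$ in $C^1$.

As $\rho\to0$, the field $H$ tends to the axisymmetric stepped field in $C^{1,\alpha}$. The matrix $\mathcal M$, the area elements, and $[\partial_nq]\circ\Theta$ converge uniformly. We can therefore add to $\hat A$ a field of piecewise $H^1$ norm $o(1)\|\hat\xi\|_{1/2}$ to obtain a pair $(A',\hat\xi)$ that is admissible for $\rho=0$. Choosing the gauge in which \eqref{gauge} holds for $A'$, we see that the two values of $W$ differ by at most
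\[
o(1)\Bigl(\sum_j\|\curl A'\|^2_{L^2(\Omega_j)}+\|\hat\xi\|^2_{1/2}\Bigr).
\]
By \eqref{coer}, $W\ge0$ for small $\rho$. Theorem \ref{t2} is proved.

\section{Concluding remarks/Open problems}

We have shown that every nondegenerate tokamak equilibrium with nested flux surfaces persists under arbitrary small deformations of the wall, provided finitely many weak current sheets are allowed. For $\rho=0$, Proposition \ref{p41} also gives a rigorous many-interface approximation of the Grad--Shafranov solution. The pressure jumps of the approximation add up to the full pressure drop of the basic state. With $B$ read as the velocity and $-p$ as the Bernoulli function, Theorem \ref{t1} is a persistence theorem for steady axisymmetric Euler flows with swirl, in the class of flows with vortex sheets.

Our results do not contradict Grad's objection, since the solutions are discontinuous. We also make no claim that the field lines inside a shell lie on nested surfaces. The size $\varepsilon$ of the admissible deformations depends on $\delta$, and the analytic continuation in Proposition \ref{p51} gives no rate. It would be interesting to know how $\delta$ must depend on $\|\rho\|$, and whether one can let $N\to\infty$ in a fixed deformed vessel to obtain a continuous pressure. Numerical results \cite{Qu} suggest that a given stepped equilibrium can cease to exist far from symmetry.

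In Theorem \ref{t2} the required toroidal field depends on $\delta$, and we do not determine when the energy principle holds for the original field $B$. Basic states with a separatrix, for which (H1) fails, are not treated here either.

\end{document}
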